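\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conj}{Conjecture}
\newtheorem*{assumption}{Assumption}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathbf T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\DeclareMathOperator{\tr}{tr}
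\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Sel}{Sel}

\title[Base change for definite unitary groups and automorphic periods]{Real quadratic base change for definite unitary groups: Galois periods and a divisibility of automorphic periods in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a stable automorphic representation of a definite unitary group in $N$ variables over a totally real field $F$, and let $E/F$ be an unramified, totally real quadratic extension. Under some local conditions, we compute the Galois period of the base change of $\pi$ to $E$, for every $N$. The square of its absolute value is $2L(1,\pi,\Ad\otimes\chi_E)/L(1,\pi,\Ad)$. Under Taylor--Wiles hypotheses, we deduce that this algebraic number is $p$-adically divisible by the corresponding quotient of orders of Bloch--Kato Selmer groups. This is one divisibility of the integral period relation for base change, in arbitrary rank. We also show that the other divisibility propagates through congruences. The proof combines a relative trace identity between two different unitary groups with a simultaneous non-vanishing theorem for central Rankin--Selberg values.
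\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bloch--Kato conjecture predicts how integrally normalized periods change under base change. For $\GL_2$ this question goes back to Doi--Hida--Ishii \cite{DHI} and Hida \cite{Hi}, and Tilouine--Urban \cite{TU} answered it for the quadratic base change of classical modular forms. Ricoul \cite{Ri1,Ri2} recently obtained one divisibility for two transfers to $\GL_3$ over a real quadratic field. The twisted adjoint $L$-values in his work are not critical, and he normalizes them by new middle-degree periods, whose definition depends on the rank being small.

Here we treat real quadratic base change for definite unitary groups of any rank. In this setting the twisted adjoint value is critical, and the period relation becomes a statement about $L$-values and Selmer groups alone. The earlier works start from a known formula for a period over a Galois-fixed subgroup, such as Flicker's. To our knowledge no such formula is available in the literature for unitary groups of general rank, and most of this paper is devoted to proving one.

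\subsection{A conjectural integral period relation}\label{setting}
Let $F$ be a totally real field, $E/F$ a totally real quadratic extension with character $\chi_E$, and $K/F$ a CM quadratic extension. The field $L=KE$ contains a second CM quadratic extension $K'=F(\sqrt{-D})$ of $F$. We assume throughout that, for a suitable choice of $D$:
\begin{itemize}
\item[(H1)] every place of $F$ that does not split in $E$ is unramified in $E$, and both $2$ and $D$ are units there;
\item[(H2)] some place of $K$ above $2$ has odd ramification index over $\Q$.
\end{itemize}
An example is $F=\Q(\sqrt{221})$, $E=\Q(\sqrt{13},\sqrt{17})$, $K=F(\sqrt{-39})$, $D=3$. The words \emph{split} and \emph{inert}, used alone, always refer to $E/F$. All real places are split.

Let $U_N$ and $U'_N$ be the unitary groups over $F$ of the form $\sum x_i\bar y_i$ on $K^N$ and on $K'^N$. Over $E$ both become the unitary group of $L^N$. We call an automorphic representation $\pi$ of $U_N(\A)$ \emph{$E$-stable} if it is spherical at the inert places, and its base change $\Pi$ to $\GL_N(\A_K)$ is cuspidal and remains cuspidal over $L$. The weight and the ramification at split places are arbitrary. Such a $\pi$ has a base change $\pi_E$ to $U_N(\A_E)$, and
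\begin{equation}\label{factor}
L(s,\pi_E,\Ad)=L(s,\pi,\Ad)\,L(s,\pi,\Ad\otimes\chi_E).
\end{equation}
Here $\Ad$ has dimension $N^2$, and archimedean factors are omitted. These functions are finite and non-zero at $s=1$. We put
\[
\RR(\pi)=\frac{L(1,\pi,\Ad\otimes\chi_E)}{L(1,\pi,\Ad)} .
\]
The Euler factors at split places cancel in this quotient.

Let $\OO$ be the ring of integers of a large $p$-adic field, and let $\eta_\pi\in\OO$ be the congruence number of $\pi$ (\S\ref{TWsec}). Following Hida, define the \emph{canonical period} $\Omega(\pi)=L(1,\pi,\Ad)/\eta_\pi$, and likewise $\Omega(\pi_E)$. Let $\Sel(V)$ denote the Bloch--Kato Selmer group over $F$ of $V$, with divisible coefficients. The motives $\Ad$ and $\Ad\otimes\chi_E$ should have the same Deligne period, which leads to the following expectation.

\begin{conj}
Under Assumption $\mathrm{(TW)}$ of \S\ref{TWsec}, one has $\Omega(\pi_E)\sim\Omega(\pi)^2$. Equivalently,
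\[
\ord\RR(\pi)=\len\Sel(\Ad\otimes\chi_E)-\len\Sel(\Ad).
\]
\end{conj}

Assumption (TW) consists of the hypotheses of a minimal $R=\TT$ theorem, together with the condition that $p$ does not divide the dimension of a space of fixed vectors.

\subsection{Main result}

\begin{mainthm}[Theorem \ref{main}]\label{thmA}
Let $N\ge2$, let $\pi$ be $E$-stable, and assume $\mathrm{(TW)}$. Then $\Omega(\pi)^2\mid\Omega(\pi_E)$. Equivalently,
\[
\ord\frac{L(1,\pi,\Ad\otimes\chi_E)}{L(1,\pi,\Ad)}\ \ge\ \len\Sel(\Ad\otimes\chi_E)-\len\Sel(\Ad).
\]
If equality holds for $\pi$, then it holds for every representation of the same weight and level that is congruent to $\pi$.
\end{mainthm}

For self-dual representations the theorem can be applied to both $K$ and $K'$, when both satisfy the hypotheses. In rank three this reduces the full conjecture to the case of $\GL_2$ (Corollary \ref{selfdual}).

\subsection{A formula for the Galois period}
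The relevant subgroup of $U_N(\A_E)$ is $U'_N(\A)$, rather than the group $U_N(\A)$ on which $\pi$ lives. With the quadratic character $\chi'$ and the measures of \S\ref{notation}, set
\[
Z_N(\Phi)=\int_{[U'_N]}\Phi(g)\chi'(g)^{N-1}\,dg .
\]
Let $\V_\pi\subset\pi$ be the space of forms that are spherical at all inert places. The analogous space $\V_{\pi_E}$ is isometric to the space of operators $\V_\pi\otimes\overline{\V}_\pi$ with its Hilbert--Schmidt norm (\S\ref{galperiod}). Write $\Phi_X$ for the form attached to an operator $X$.

\begin{mainthm}[Theorem \ref{formula}]\label{thmB}
Let $N\ge1$ and let $\pi$ be $E$-stable. For every $X\in\V_\pi\otimes\overline{\V}_\pi$,
\[
|Z_N(\Phi_X)|^2=2\,\frac{L(1,\pi,\Ad\otimes\chi_E)}{L(1,\pi,\Ad)}\;|\tr X|^2 .
\]
\end{mainthm}

The change of group and the character $\chi'^{N-1}$ are predicted by Prasad \cite{Pr}, and formulas of this shape by Sakellaridis--Venkatesh \cite{SV}. Getz--Wambach \cite{GW} related the non-vanishing of such periods to base change, under local hypotheses. Theorem \ref{thmA} requires the exact value.

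\subsection{Simultaneous non-vanishing of central values}
We prove Theorem \ref{thmB} by induction on $N$. The next result supplies the representation of smaller rank.

\begin{mainthm}[Theorem \ref{nv}]\label{thmC}
Let $\pi$ be $E$-stable on $U_{n+1}$, with $n\geq 1$. There is an $E$-stable $\sigma$ on $U_n$, with base change $\Sigma$, such that
\[
L(\tfrac12,\Pi\times\Sigma^\vee)\cdot L(\tfrac12,\Pi\times\Sigma^\vee\otimes\chi_E\circ N_{K/F})\neq0 .
\]
\end{mainthm}

For the first factor alone this is known from the Burger--Sarnak method; see \cite[Theorem 1.2]{Zh} and \cite{BLZZ}.

\subsection{Method of proof}
We first compare a relative trace formula on $U_N$ with one on $U_N/E$. At split places the comparison is formal. At an inert place exactly one of $K$ and $K'$ splits, and the comparison is the Jacquet--Rallis fundamental lemma \cite{JR,Yun,BP}, read in one direction or the other. Leslie \cite{Les} made a related use of that lemma for unitary periods on $\GL_N$. In our case the two sides carry signs at complementary sets of places, and a reciprocity law shows that these signs agree globally.

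The Ichino--Ikeda formula then evaluates the product of the Galois periods of $\pi_E$ and $\sigma_E$, provided the two central values of Theorem \ref{thmC} are non-zero. To arrange this, we start from one non-zero value. A $2$-adic congruence produces a non-vanishing twist by a character $\psi$ of large $2$-power order, and $\psi$ is chosen to be Galois conjugate to its twist by $\chi_E$. The use of tame congruences to propagate non-vanishing is taken from Kriz--Nordentoft \cite{KN}. Tame norm relations for these groups appear in Lai--Skinner \cite{LS}.

The deduction of Theorem \ref{thmA} follows the linear form method of \cite{Hi,TU,Ri1}.

\subsection{Comments}
We do not prove the opposite divisibility in general. It appears to require a version of Theorem \ref{thmC} modulo $p$, and our $2$-adic argument gives no information modulo $p$. We also do not prove the conjecture of \cite{Ri1}, which concerns a quasi-split group and a non-critical value.

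Condition (H1) excludes $F=\Q$. It lets us work with the unramified fundamental lemma only. Condition (H1) and the sphericity of $\pi$ can always be achieved by a totally real quadratic base change. Condition (H2) is used only in Lemma \ref{roots}. We use the endoscopic classification \cite{Mok,KMSW}, and our results depend on the same inputs as it does.

\subsection{Outline}
Section \ref{s2} defines the Galois period constant $z(\pi)$. Section \ref{s3} proves the relative trace identity. Sections \ref{s4}, \ref{s5} and \ref{s6} prove Theorems \ref{thmC}, \ref{thmB} and \ref{thmA}, in that order.

\subsection{Notation}\label{notation}
We write $\A=\A_F$ and $[G]=G(F)\backslash G(\A)$. A bar denotes complex conjugation, and $\theta$ is the generator of $\Gal(L/K')$. The characters of $K/F$ and $K'/F$ are $\chi_K$ and $\chi_{K'}$. When $N=n+1$, we view $U_n$ and $U'_n$ as the stabilizers of the last basis vector $e$.

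Every inert place is unramified in $L$. Let $\II$ be the set of inert places that split in $K$, and $\II'$ the set of the others, which split in $K'$. Above each inert $v$ we fix a normalized valuation $w$ of $L$.

Define a character of $[U_1]$ by $\chi(z/\bar z)=\chi_E(z\bar z)$ for $z\in\A_K^\times$, and define $\chi'$ on $[U'_1]$ in the same way. Characters of $U_1$ and $U'_1$ are evaluated on $U_N$ and $U'_N$ through the determinant. Both $\chi$ and $\chi'$ have order two, and
\[
\chi(g)=\prod_{v\in\II}(-1)^{w(\det g_v)},\qquad \chi'(g)=\prod_{v\in\II'}(-1)^{w(\det g_v)} .
\]

On all unitary groups, over $F$ or $E$, we use the product of the local Haar measures that give volume one to the integral points at finite places and to the whole group at real places.

We fix $\C\simeq\overline{\Q}_p$ and a large finite extension $\KK/\Q_p$, with integers $\OO$ and normalized valuation $\ord$. We write $x\mid y$ for $\ord x\le\ord y$, and $x\sim y$ for $\ord x=\ord y$.

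\section{Base change and Galois periods}\label{s2}

\subsection{Automorphic representations of definite unitary groups}
We use the following facts, over both $F$ and $E$. For the first two, see \cite{Mok}, \cite[Theorem 1.7.1]{KMSW} and the summary in \cite[\S2.3]{LTXZZ}.
\begin{itemize}
\item[(U1)] Every automorphic representation of $U_N(\A)$ has a weak base change to $\GL_N(\A_K)$ and associated Galois representations. The base change is cuspidal if one of the Galois representations is irreducible, or if the component at some place split in $K$ is supercuspidal.
\item[(U2)] Let $\Pi$ be regular algebraic, conjugate self-dual and cuspidal. The automorphic representations with base change $\Pi$ are the restricted products of members of the finite local packets. Each has multiplicity one and is everywhere tempered. The packets at real places are singletons, and an unramified packet has exactly one spherical member. The Galois representations $\rho_\Pi$ satisfy local-global compatibility.
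\item[(U3)] If $\tau$ is an irreducible representation of $U_N(F_v)$, then $g\mapsto\tau(\bar g)$ is isomorphic to $\tau^\vee$ \cite[Chapter 4]{MVW}.
\item[(U4)] If $\tau$ and $\tau'$ are irreducible representations of $U_{n+1}(F_v)$ and $U_n(F_v)$, then $\dim\Hom_{U_n(F_v)}(\tau,\tau')\le1$ \cite{AGRS}.
\end{itemize}
At real places, (U3) and (U4) are classical.

\subsection{The Galois period}\label{galperiod}
For each split $v$, choose a place $v_1$ of $E$ above it. The isomorphisms $K_v\simeq L_{v_1}\simeq K'_v$ identify $U_N(F_v)$ with $U'_N(F_v)$. Hence
\[
U_N(E\otimes F_v)=U'_N(F_v)^2\simeq U_N(F_v)^2,
\]
with $U'_N(F_v)$ embedded diagonally. We always use these coordinates, and they respect our measures. Let $G_N$ be the restricted product of the $U_N(F_v)$ over all split places. The characters $\chi$ and $\chi'$ are trivial on $G_N$.

Let $\pi$ be $E$-stable. Then $\V_\pi$ is an irreducible representation of $G_N$. We define $\pi_E$ to be the member of the packet of $\Pi_L$ that is spherical at the inert places and equals $\pi_v$ at both places above each split $v$. The two identifications $K_v\simeq K'_v$ differ by conjugation. So, by (U3), the component of $\pi_E$ at $v$ is $\pi_v\boxtimes\pi_v^\vee$ in our coordinates. We fix a $G_N^2$-equivariant isometry
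\[
\V_\pi\otimes\overline{\V}_\pi\longrightarrow\V_{\pi_E},\qquad X\longmapsto\Phi_X .
\]
The form $Z_N$ is invariant under the diagonal $G_N$. By Schur's lemma there is a number $z(\pi)$ with
\[
Z_N(\Phi_X)=z(\pi)\tr X .
\]

\begin{lemma}\label{rigid}
Let $\pi$ be $E$-stable, and let $\tau$ be an automorphic representation that is spherical at the inert places.
\begin{enumerate}
\item Let $\tau$ be a representation of $U_N(\A)$. If $\tau_v\simeq\pi_v$ for almost all $v$ that split completely in $L$, then $\tau=\pi'$ or $\pi'\otimes\chi$, for an $E$-stable $\pi'$ with base change $\Pi$. Also $\pi\otimes\chi\ne\pi$.
\item Let $\tau$ be a representation of $U_N(\A_E)$ on which $Z_N\ne0$. Then $\tau_v\simeq\tau_{v,1}\boxtimes\tau_{v,1}^\vee$ at every split $v$, and the Galois representations of $\tau$ are invariant under $\Gal(L/K)$. If $\tau_{v,1}\simeq\pi_v$ for almost all $v$ that split completely in $L$, then $\tau=\pi'_E$ with $\pi'$ as in (1).
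\end{enumerate}
\end{lemma}

\begin{proof}
The places of $L$ of degree one over $F$ have density one, so they determine a semisimple representation of $\Gal(\overline L/L)$. In (1), the base change of $\tau$ therefore becomes $\Pi_L$ over $L$. By \cite{AC} it is $\Pi$ or $\Pi\otimes\chi_E\circ N_{K/F}$, and these two differ because $\Pi_L$ is cuspidal. In (2), the shape of $\tau_v$ follows from the existence of a diagonally invariant form. The remaining claims follow from the same density argument and (U2).
\end{proof}

\section{A relative trace identity}\label{s3}

In this section $N=n+1\ge2$.

\subsection{The fundamental lemma as a count of lattices}
Let $k$ be a non-archimedean local field of characteristic zero, with integers $\mathfrak o$. Let $A$ be a finite commutative $k$-algebra, and let $\mu:A\to k$ be a linear form such that the pairing $\mu(ab)$ is non-degenerate. Let $R\subset A$ be an order that is a product of monogenic $\mathfrak o$-algebras.

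Let $l$ be either $k\times k$ or the unramified quadratic field over $k$. Give $A\otimes l$ the hermitian form $\mu(a\bar b)$, and consider the self-dual $R$-stable $\mathfrak o_l$-lattices that contain $1$. If $l$ is a field, let $O(l)$ be their number. If $l=k\times k$, they are the lattices $\Lambda\times\Lambda^\vee$, where $\Lambda$ is an $R$-module with $R\subset\Lambda\subset R^\vee$, and we put $O(l)=\sum_\Lambda(-1)^{\len_{\mathfrak o}\Lambda/R}$.

\begin{lemma}\label{FL}
The two numbers $O(l)$ are equal.
\end{lemma}

\begin{proof}
Both are multiplicative in $R$, so we may assume $R=\mathfrak o[t]$. If $R\not\subset R^\vee$, both vanish. If $R^\vee/R$ has odd length, both vanish again: there is no self-dual lattice over the field, and $\Lambda\mapsto\Lambda^\vee$ reverses the signs.

In the remaining case, consider
\[
\begin{pmatrix}t&1\\ \mu&0\end{pmatrix}
\]
as an endomorphism of $A\oplus k$, and as a self-adjoint endomorphism of the split hermitian space $(A\otimes l)\oplus l$, with $l$ the field. These are matching relatively regular semisimple elements in the sense of Jacquet--Rallis. The two numbers $O(l)$ are their orbital integrals for the characteristic functions of the integral matrices, transfer factor included; this is Yun's description \cite[\S2]{Yun}. The integrals agree by the fundamental lemma for Lie algebras, proved in every residue characteristic in \cite[Theorem 1]{BP}.
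\end{proof}

\subsection{A reciprocity law}

\begin{lemma}\label{sign}
If $a\in K^\times$ and $b\in K'^\times$ satisfy $a\bar a=b\bar b$, then
\[
\prod_{v\in\II}(-1)^{w(a)}\prod_{v\in\II'}(-1)^{w(b)}=1 .
\]
\end{lemma}

\begin{proof}
If $a+b\neq0$, put $t=a+\bar a+b+\bar b\in F$. Then
\[
at=N_{L/K}(a+b),\qquad bt=N_{L/K'}(a+b).
\]
So $t\ne0$, and $w(at)$ is even for $v\in\II$, while $w(bt)$ is even for $v\in\II'$. If $a+b=0$, then $a\in F$, and $t=a$ has the same properties. In both cases the product equals $\prod_v\chi_{E,v}(t)=1$.
\end{proof}

\subsection{Comparison of the geometric sides}
Let $f=\otimes f_v$ and $f'=\otimes f'_v$ be test functions on $U_N(\A)$ and $U_N(\A_E)$, with automorphic kernels $k_f$ and $k_{f'}$. Put
\[
J(f)=\int_{[U_n]}k_f(h,h)\chi(h)\,dh,\qquad
I(f')=\int_{[U'_n]}\int_{[U'_N]}k_{f'}(h,g)\chi'(h)^{n-1}\chi'(g)^n\,dg\,dh .
\]
We say that $f$ and $f'$ \emph{match} if both are the characteristic functions of the integral points at every inert place, and $f_v(y)=\int f'_v(yg,g)\,dg$ at every split place. A matrix $\gamma$ is \emph{regular} if
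\[
\Delta(\gamma)=\det(e,\gamma e,\dots,\gamma^ne)\neq0 .
\]

\begin{prop}\label{geom}
There is a sign $\varepsilon$, independent of the test functions, with the following property. If $f$ and $f'$ match, and $f_v$ is supported on regular elements for some real $v$, then $I(f')=\varepsilon J(f)$.
\end{prop}

\begin{proof}
\emph{Orbits.} By a \emph{triple} $(A,\mu,\gamma)$ we mean a commutative $F$-algebra $A$ of dimension $N$, a non-degenerate linear form $\mu$ on $A$ with $\mu(1)=1$, and a generator $\gamma$ of the $K$-algebra $A\otimes K$ with $\gamma\bar\gamma=1$. The form $\mu(a\bar b)$ makes each of
\[
A\otimes K,\qquad A\otimes K',\qquad A^\gamma=\{a\in A\otimes L:\gamma\,\theta(a)=a\}
\]
a hermitian space of dimension $N$. The first is a space over $K$, and the other two are spaces over $K'$. We call such a space \emph{standard} if it has an orthonormal basis.

A regular $\gamma\in U_N(F)$ gives a triple: $A$ is the algebra of self-adjoint elements of $K[\gamma]$, and $\mu(a)=\langle ae,e\rangle$. The map $a\mapsto ae$ is an isometry $A\otimes K\simeq K^N$. By Witt's theorem, the regular $U_n(F)$-conjugacy classes correspond to the isomorphism classes of triples with $A\otimes K$ standard.

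Now let $x\in U_N(E)$, and suppose that $s=x\,\theta(x)^{-1}$ is regular. Both the adjoint and $\theta$ preserve $L[s]$ and invert $s$. Galois descent gives $L[s]=A\otimes L$ with $s\in A\otimes K$, and hence a triple with $\gamma=s$ and $\mu(a)=\langle ae,e\rangle$. Since $s\theta=x\theta x^{-1}$, the map $a\mapsto ae$ identifies $A\otimes K'$ with $K'^N$ and $A^\gamma$ with $xK'^N$. So the regular classes in $U'_n(F)\backslash U_N(E)/U'_N(F)$ correspond to the triples with $A\otimes K'$ and $A^\gamma$ standard.

Regular orbits have trivial stabilizers, and no other orbit contributes. Thus $I(f')$ and $J(f)$ are sums over triples of products of local orbital integrals.

\emph{Split places.} Here each of the three hermitian spaces is isometric to $A\otimes L_{v_1}$. If $\gamma$ and $x=(x_1,x_2)$ have the same triple, then $x_1x_2^{-1}$ is $U_n(F_v)$-conjugate to $\gamma$. The two orbital integrals are therefore equal.

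\emph{Inert places.} If $\gamma$ is not integral at $v$, both orbital integrals vanish, and we put $O_v=0$. Otherwise $\OO_{K_v}[\gamma]$ is stable under conjugation, so it equals $R\otimes\OO_{K_v}$ for an order $R$ of $A\otimes F_v$. This order becomes monogenic after an \'etale base change. Hence each local factor of its reduction has embedding dimension at most one, and is monogenic over the finite residue field. By Nakayama's lemma, $R$ is a product of monogenic algebras. Lemma \ref{FL} gives
\[
O_v:=O(K_v)=O(K'_v).
\]

If $O_v\ne0$, then $A\otimes K_v$ and $A\otimes K'_v$ both contain $R$-stable self-dual lattices. So does $A^\gamma\otimes F_v$: extend the lattice of $A\otimes K'_v$ to $\OO_{L_v}$ and descend it along $\gamma\theta$. All three spaces are then standard at $v$. By the Hasse principle for hermitian forms, a triple with $O_v\neq0$ for every inert $v$ occurs in $I$ if and only if it occurs in $J$.

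Fix such a triple, represented by $\gamma$ and by $x$. A split or unramified unitary group acts transitively on self-dual lattices. The orbital integral of $\gamma$ is therefore the sum of $\chi_v(h)$ over the $\gamma$-stable self-dual lattices $h\OO_{K_v}^N$ that contain $e$. At $w$, the index of $\OO_{K_v}[\gamma]e$ relative to the standard lattice is $w(\Delta(\gamma))$. So this integral is
\[
(-1)^{w(\Delta(\gamma))}O_v\quad(v\in\II),\qquad O_v\quad(v\in\II').
\]
The orbital integral of $x$ is the sum of $\chi'_v(h)^{n-1}\chi'_v(g)^n$ over the pairs of self-dual lattices $\Lambda_1=h\OO_{K'_v}^N\ni e$ and $\Lambda_2=g\OO_{K'_v}^N$ with $x(\Lambda_2\otimes\OO_{L_v})=\Lambda_1\otimes\OO_{L_v}$. By unramified descent, $\Lambda_2$ exists exactly when $\Lambda_1$ is $R$-stable, and it is then unique. Moreover $w(\det g)=w(\det h)-w(\det x)$. Put $\Delta'(x)=\Delta(s)(\det x)^{-n}$. This integral is then
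\[
O_v\quad(v\in\II),\qquad(-1)^{w(\Delta'(x))}O_v\quad(v\in\II').
\]

\emph{The global sign.} It remains to show that
\[
\prod_{v\in\II}(-1)^{w(\Delta(\gamma))}\prod_{v\in\II'}(-1)^{w(\Delta'(x))}
\]
does not depend on the triple. From $\theta(s)=s^{-1}$ we get $\theta\Delta(s)=(-1)^{n(n+1)/2}(\det s)^{-n}\Delta(s)$. Hence $\theta\Delta'(x)=(-1)^{n(n+1)/2}\Delta'(x)$. Computing Gram determinants gives
\[
\Delta'(x)\overline{\Delta'(x)}=\det\big(\mu(\gamma^{i-j})\big)_{0\le i,j\le n}=\Delta(\gamma)\overline{\Delta(\gamma)} .
\]
For two triples, the quotients $\Delta(\gamma)/\Delta(\tilde\gamma)\in K$ and $\Delta'(x)/\Delta'(\tilde x)\in K'$ therefore have the same norm. Lemma \ref{sign} finishes the proof.
\end{proof}

\subsection{The spectral identity}

\begin{prop}\label{spec}
Let $\pi$ be $E$-stable on $U_N$. For $\phi_1,\phi_2\in\V_\pi$,
\[
\overline{z(\pi)}\;Z_n\big(\Phi_{\phi_1\otimes\bar\phi_2}|_{U_n(\A_E)}\big)=2\varepsilon\int_{[U_n]}\phi_1(h)\overline{\phi_2(h)}\chi(h)\,dh .
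\]
\end{prop}

\begin{proof}
We may assume that the $\phi_i$ are pure tensors. Let $S$ be a finite set of split places that contains the real places and outside which all data are unramified. Choose $f$, equal to the unit outside $S$, such that $\pi(f)=\phi_1\otimes\bar\phi_2$ and such that $f$ kills the other members of the packet of $\pi$.

We can also require regular support at a real place $v$. Indeed, the regular set is open and dense in $U_N(F_v)$, so no non-zero matrix coefficient of $\pi_v$ vanishes on it. The functions supported there thus give all of $\mathrm{End}(\pi_v)$.

At split places put $f'_v(y_1,y_2)=f_v(y_1y_2^{-1})\beta_v(y_2)$, where $\beta_v$ has integral one and is the unit outside $S$. Then $f$ and $f'$ match.

Let $\mathcal H$ be the spherical Hecke algebra at the places outside $S$ that split completely in $L$. For $t\in\mathcal H$, the functions $t*f$ and $(t\otimes1)*f'$ also match. The quotients are compact, so the spectral expansions of $I$ and $J$ converge absolutely. They define two atomic measures on the compact space of unitary Satake parameters for $\mathcal H$. By Proposition \ref{geom} and the Stone--Weierstrass theorem, these measures differ by the factor $\varepsilon$.

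Compare their masses at the parameter of $\pi$. By Lemma \ref{rigid} and the choice of $f$, only $\pi$ and $\pi\otimes\chi$ contribute to $J$. Each contributes $\int\phi_1\bar\phi_2\chi$, since $\chi=1$ on the support of $f$. Only $\pi_E$ contributes to $I$. For an orthonormal basis $(\varphi_i)$ of $\V_\pi$ adapted to the level, its contribution is
\[
\sum_{i,j}Z_n\big(\pi_E(f')\Phi_{\varphi_i\otimes\bar\varphi_j}\big)\,\overline{Z_N(\Phi_{\varphi_i\otimes\bar\varphi_j})}
=\overline{z(\pi)}\,Z_n(\Phi_{\pi(f)}).\qedhere
\]
\end{proof}

\section{Simultaneous non-vanishing}\label{s4}

Let $\pi$ be $E$-stable on $U_{n+1}$. For $\sigma$ automorphic on $U_n$, let $p_\sigma$ denote restriction to $[U_n]$ followed by orthogonal projection to $\sigma$. By the Ichino--Ikeda formula \eqref{IIformula} below, Theorem \ref{thmC} follows from the next statement.

\begin{theorem}\label{nv}
There is an $E$-stable $\sigma$ on $U_n$ such that $p_\sigma$ and $p_{\sigma\otimes\chi}$ are both non-zero on $\V_\pi$.
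\end{theorem}

\subsection{Integral Kirillov vectors}
Let $k$ be a non-archimedean local field of characteristic zero and residue characteristic $q_0$, and let $\mathbf e$ be an unramified additive character of $k$. Let $N_j\subset P_j\subset\GL_j(k)$ be the upper unipotent and mirabolic subgroups. Let $\tau$ be an irreducible generic representation of $\GL_{n+1}(k)$. Restriction to $\GL_n(k)$ is injective on its Whittaker model, and the image contains $\mathcal S=C_c^\infty(N_n\backslash\GL_n(k),\mathbf e)$ \cite{BZ}. The following integral version is standard; compare \cite[\S3.1]{EH}.

\begin{lemma}\label{kir}
Let $B\subset\C$ be a ring containing $1/q_0$ and all roots of unity of $q_0$-power order. Let $W$ be a smooth vector of $\mathrm{Ind}_{N_{n+1}}^{P_{n+1}}\mathbf e$ with $W(1)=1$. Then $B[P_{n+1}]W$ contains every $B$-valued element of $\mathcal S$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $r(g)$ be the last row of $g\in\GL_n(k)$. The unipotent element with last column $x\in k^n$ acts as multiplication by $\mathbf e(r(g)x)$. In particular $r$ is bounded on the support of a smooth vector. By finite Fourier inversion, $B[P_{n+1}]W$ is stable under multiplication by $\mathbf 1_Y\circ r$ for every compact open $Y\subset k^n$.

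Let $\varphi\in\mathcal S$ be $B$-valued. By induction, some element of $B[P_n]W$ agrees with $\varphi$ on $P_n$. By smoothness it agrees with $\varphi$ above a neighbourhood of $r(1)$. Applying this to the translates of $\varphi$ gives the same conclusion near every point of $k^n\smallsetminus\{0\}$. Now partition the compact set $r(\mathrm{supp}\,\varphi)$ into small open sets and add the pieces.
\end{proof}

\subsection{A first non-zero period}
Fix an odd prime $\ell>n(n+1)$. Choose three distinct odd finite places $v_0,v_1,v_2$ of $F$ that split completely in $L$, such that $\pi_{v_1}$ is unramified and $\mathrm Nv_1\equiv1\pmod\ell$. Let $\xi$ be a character of $\OO_{v_1}^\times$ of order $\ell$.

The tempered representations $\pi_{v_0}$ and $\pi_{v_1}$ are generic. Using the spaces $\mathcal S$, choose a non-zero pure tensor $\phi\in\V_\pi$ such that $\phi_{v_0}$ lies in a supercuspidal Bernstein component for $\GL_n(F_{v_0})$, and $\GL_n(\OO_{v_1})$ acts on $\phi_{v_1}$ by $\xi\circ\det$.

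We have $U_{n+1}(\A)=SU_{n+1}(\A)U_n(\A)$. By strong approximation, some translate of $\phi$ under $SU_{n+1}(F_{v_2})$ is non-zero on $U_n(\A)$. Hence $p_\sigma\ne0$ on $\V_\pi$ for some $\sigma$ with the following properties: it is spherical at the inert places, $\sigma_{v_0}$ is supercuspidal, and $\sigma_{v_1}$ is the twist of an unramified representation by a character extending $\xi$. In particular $\sigma$ is $E$-stable. We fix this $\sigma$, and we shall prove Theorem \ref{nv} for one of its twists.

Let $\mathcal W\subset\V_\pi\otimes\overline{\V}_\sigma$ be the space of forms on $U_{n+1}\times U_n$ that are invariant under the diagonal $U_n(F_\infty)$. For a finite order character $\psi$ of $[U_1]$, unramified at the inert places, put
\[
\mathcal P_\psi(\varphi)=\int_{[U_n]}\varphi(h,h)\psi(h)\,dh\qquad(\varphi\in\mathcal W).
\]
Then $\mathcal P_\psi\ne0$ if and only if $p_{\sigma\otimes\psi^{-1}}\neq0$ on $\V_\pi$. Fix a pure tensor $\varphi$ with $\mathcal P_1(\varphi)\ne0$, and a neat subgroup $C=\prod C_v\subset U_n(\A_f)$ that fixes it.

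On the finite adeles, the elements of $\mathcal W$ are obtained by applying a fixed $U_n$-invariant linear form to algebraic modular forms. This has two consequences.

First, $\mathcal W$ is stable under $\mathrm{Aut}(\C/M)$ for some number field $M$, and $\mathcal P_\psi$ is a finite sum with rational weights. The vanishing of $\mathcal P_\psi$ thus depends only on the conjugacy class of $\psi$ over $M$. Choose $j_0\geq 1$ such that, for $j>j_0$, a primitive $2^j$-th root of unity is conjugate over $M$ to its negative. If $\psi$ has order $2^j$ with $j>j_0$, and $\psi^{2^{j-1}}=\chi$, then
\begin{equation}\label{conjug}
\mathcal P_\psi\ne0\iff\mathcal P_{\psi\chi}\ne0 .
\end{equation}

Second, fix $\C\simeq\overline{\Q}_2$ and let $B\subset\C$ be the valuation ring. By finiteness of class numbers, an algebraic modular form is $2$-adically bounded on any set of finite adeles whose components at $2$ lie in a compact set. Our function $\varphi$ is left invariant under $U_n(F)$, and $U_n(F)\backslash U_n(\A_f)$ is compact. After scaling, we may therefore assume that every translate of $\varphi$ at odd finite places is $B$-valued on $U_n(\A_f)$.

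\subsection{Auxiliary primes and roots of $\chi$}
Let $\QQ$ be the set of odd finite places $q$ with the following properties: $q$ splits completely in $L$; the vector $\varphi$ is spherical at $q$ and $C_q=U_n(\OO_q)$; and, for one of the two identifications of the groups at $q$ with general linear groups,
\[
L(\tfrac12,\pi_q\times\sigma_q^\vee)\in B^\times .
\]
We use that identification at $q$.

\begin{lemma}\label{cheb}
If $L'/L$ is a Galois extension of $2$-power degree, every element of $\Gal(L'/L)$ is the Frobenius element of infinitely many places above $\QQ$.
\end{lemma}

\begin{proof}
The inverse of the local factor is $\det(1-\rho(\mathrm{Frob}))$, for the $2$-adic representation $\rho=\rho_\Pi\otimes\rho_\Sigma^\vee(1)$ of dimension $n(n+1)$. Inertia above $v_1$ acts on $\rho$ by a scalar character of order $\ell$. So some $u$ in a pro-$\ell$ subgroup of $\Gal(\overline L/L)$ acts as a primitive $\ell$-th root of unity. This $u$ is trivial on $L'$.

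Let $g\in\Gal(\overline L/L)$. The $\ell$-th roots of unity are distinct in the residue field of $B$, and $\ell>\dim\rho$. Hence $\det(1-\rho(gu^i))$ is a unit for some $i$. Now apply Chebotarev's theorem, with places of degree one, to the compositum of $L'$ and the field cut out by a reduction of $\rho$.
\end{proof}

\begin{lemma}\label{roots}
Let $m\ge8$ be a power of $2$. There is a character $\psi$ of $U_1(F)\backslash U_1(\A_f)$, trivial on $U_1(\OO_v)$ for all $v\notin\QQ$, such that $\psi^m=\chi$.
\end{lemma}

\begin{proof}
By Pontryagin duality, we must show that $\chi$ kills the $m$-torsion of the compact group $U_1(F)\backslash U_1(\A_f)/\prod_{v\notin\QQ}U_1(\OO_v)$. So let $x^m=\alpha u$, with $\alpha\in U_1(F)$ and $u\in\prod_{v\notin\QQ}U_1(\OO_v)$.

The element $\alpha$ is an $m$-th power at all places above $\QQ$. Apply Lemma \ref{cheb} to the splitting field of $X^m-\alpha$ over $L$. Every element of its Galois group fixes a root, so $\alpha$ is an $m$-th power at almost all places of $L$.

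The extension $L/K$ is unramified. By (H2), $L$ has a dyadic place of odd ramification index, so $L\cap\Q(\mu_{2^\infty})=\Q$. Wang's theorem \cite[Chapter X, Theorem 1]{AT} then gives
\[
\alpha\in L^{\times m}\cup2^{m/2}L^{\times m}.
\]
All valuations of $\alpha$ are divisible by $m$, so the same dyadic place excludes the second set. Thus $\alpha=y^m$ with $y\in L$. The number $y\bar y$ is a totally positive root of unity, so $y\bar y=1$. Moreover
\[
\chi(x)=\prod_{v\in\II}(-1)^{w(y)} .
\]

Since $\mu_m(L)=\{\pm1\}$, the generator of $\Gal(L/K)$ sends $y$ to $\pm y$. In the first case $y\in U_1(F)$, and $\chi(x)=\chi(y)=1$. In the second case $y=a\sqrt{-D}$, with $a\in K$ and $a\bar a=1/D$. Apply Lemma \ref{sign} to $a$ and $b=1/\sqrt{-D}$. As $D$ is a unit at the inert places, we again get $\chi(x)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{nv}}
Take $\psi$ as in Lemma \ref{roots}, with $m\geq 2^{j_0}$. It has order $2m$ and is tamely ramified at a finite set $Q\subset\QQ$. For $q\in Q$, let $C_q^1\subset\GL_n(\OO_q)$ be the subgroup defined by $\det\equiv1\pmod q$. Let $C_Q\subset C$ be the corresponding global subgroup.

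Let $W_q^\circ\in\pi_q$ be the normalized spherical Whittaker function. Let $W^1_q\in\pi_q$ be the vector whose restriction to $\GL_n(F_q)$ is supported on $N_nC_q^1$ and equals $1$ on $C^1_q$. Form $\varphi_Q$ from $\varphi$ by replacing $W_q^\circ$ with $W_q^1$ for each $q\in Q$. This form is $C_Q$-invariant, and by Lemma \ref{kir} it is $B$-valued on $U_n(\A_f)$. Fix a primitive $2m$-th root of unity $\zeta$. There is then a polynomial $\Theta\in B[X]$ such that, for all $i$,
\[
\Theta(\zeta^i)=\sum_{h\in U_n(F)\backslash U_n(\A_f)/C_Q}\varphi_Q(h,h)\psi(h)^i=\frac{\mathcal P_{\psi^i}(\varphi_Q)}{\vol C_Q}.
\]

By (U4), $\mathcal P_1$ is proportional at $q$ to the Rankin--Selberg integral $\int_{N_n\backslash\GL_n}WW'$. Take for $W'$ the normalized spherical vector of $\sigma_q^\vee$. The integral equals $L(\frac12,\pi_q\times\sigma_q^\vee)$ for $W=W_q^\circ$ \cite{JPSS}, and it equals $\vol C_q^1$ for $W=W_q^1$. Therefore
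\[
\Theta(1)=\frac{\mathcal P_1(\varphi)}{\vol C}\prod_{q\in Q}L(\tfrac12,\pi_q\times\sigma_q^\vee)^{-1}.
\]
The $2$-adic valuation of this number is finite and independent of $m$.

Suppose that $\mathcal P_{\psi^i}=0$ whenever $\psi^i$ has order greater than $2^{j_0}$. Then the monic polynomial $(X^{2m}-1)/(X^{2^{j_0}}-1)$ divides $\Theta$ in $B[X]$, so $2m/2^{j_0}$ divides $\Theta(1)$. This is impossible for large $m$. Hence $\mathcal P_{\psi^i}\neq0$ for some $\psi^i$ of order greater than $2^{j_0}$. The power of $\psi^i$ of order two is $\chi$, so \eqref{conjug} applies. The $E$-stable representation $\sigma\otimes\psi^{-i}$ has the required property. \qed

\section{The Galois period as a quotient of adjoint $L$-values}\label{s5}

\subsection{Measures and the Ichino--Ikeda formula}
Let $S$ be a finite set of split places that contains the real places and those ramified in $K$. The Tamagawa measure on $U_N(\A)$ is
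\begin{equation}\label{tam}
c_N\prod_{i=1}^NL^S(i,\chi_K^i)^{-1}\,dg .
\end{equation}
To describe $c_N$, fix an invariant form $\omega$ of top degree over $F$. Then $c_N$ is the product of $|\mathrm{disc}\,F|^{-N^2/2}$, of the ratios $|\omega|_v/dg_v$ for $v\in S$, and of the absolute values of $\omega$ relative to an integral generator for $v\notin S$. Each of these factors is squared on passing to $E$, because $E/F$ is unramified and $S$ splits. So the corresponding constant over $E$ is $c_N^2$. The same holds for $U'_N$.

Let $N=n+1$, and let $\pi$ and $\sigma$ have cuspidal base changes. Let $\phi\in\pi$ and $\phi'\in\sigma$ be products of unit vectors, spherical outside $S$. The Ichino--Ikeda formula, proved in \cite{BLZZ} (see also \cite[\S1.1]{BCZ}), reads as follows in our measures:
\begin{equation}\label{IIformula}
|\langle p_\sigma\phi,\phi'\rangle|^2=\frac{c_N}{4}\cdot\frac{L^S(\frac12,\Pi\times\Sigma^\vee)}{L^S(1,\pi,\Ad)L^S(1,\sigma,\Ad)}\cdot\alpha,
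\end{equation}
where
\[
\alpha=\prod_{v\in S}\int_{U_n(F_v)}\langle h\phi_v,\phi_v\rangle\overline{\langle h\phi'_v,\phi'_v\rangle}\,dh\in\mathbb R .
\]
We have used the unramified computation of \cite{Har}. The factor $\prod_iL^S(i,\chi_K^i)$ of the usual statement is cancelled by the change of measure \eqref{tam}.

\subsection{The period formula}

\begin{theorem}\label{formula}
For every $E$-stable $\pi$, one has $|z(\pi)|^2=2\RR(\pi)$.
\end{theorem}

\begin{proof}
Let $N=1$. Then $\pi_E=\pi\circ N_{L/K}$ is trivial on $U'_1(\A)$. The Tamagawa number of a unitary group is $2$, so \eqref{tam} gives
\[
|z(\pi)|^2=\frac{\vol([U'_1])^2}{\vol(U_1(E)\backslash U_1(\A_E))}
=\frac{4L^S(1,\chi_{K'})^2}{2L^S(1,\chi_K)L^S(1,\chi_{K'})}=2\RR(\pi).
\]

Now let $N=n+1\geq 2$. Take $\sigma$ from Theorem \ref{nv}, and put $T=p_\sigma:\V_\pi\to\V_\sigma$. By (U4) there are scalars $a$ and $b\neq0$ with
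\[
p_\sigma(\phi\chi)=b\,T\phi,\qquad
p_{\sigma_E}(\Phi_{\phi_1\otimes\bar\phi_2})=a\,\Phi_{T\phi_1\otimes\overline{T\phi_2}} .
\]
The number $b$ is real. Indeed, the antilinear involution $\phi^*(g)=\overline{\phi(\bar g)}$ preserves $\V_\pi$ and $\V_\sigma$, by (U2) and (U3). It commutes with $p_\sigma$ and with multiplication by $\chi$.

We next isolate $\sigma$ in Proposition \ref{spec}. The restrictions of $\phi_1$ and of $\Phi_{\phi_1\otimes\bar\phi_2}$ generate semisimple representations of finite length of $G_n$, which acts on the second through the first factor. Some element $t$ of the Hecke algebra of $G_n$ therefore acts on both restrictions as the projection to the $\V_\sigma$-isotypic part. Replace $\phi_1$ by $t\phi_1$. By Lemma \ref{rigid}, only $\sigma_E$ remains on the left, and only $\sigma$ and $\sigma\otimes\chi$ remain on the right. We obtain
\[
\overline{z(\pi)}z(\sigma)\,a\,\langle T\phi_1,T\phi_2\rangle
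=2\varepsilon\int_{[U_n]}(T\phi_1+b\chi T\phi_1)\bar\phi_2\chi
=4\varepsilon b\,\langle T\phi_1,T\phi_2\rangle .
\]
Hence
\begin{equation}\label{zz}
|z(\pi)z(\sigma)|^2|a|^2=16b^2 .
\end{equation}

Choose unit pure tensors $\phi\in\V_\pi$ and $\phi'\in\V_\sigma$ with $y=|\langle T\phi,\phi'\rangle|^2\ne0$, and enlarge $S$ so that they are spherical outside $S$. Apply \eqref{IIformula} to $(\phi,\phi')$, to $(\phi\chi,\phi')$, and, over $E$, to $(\Phi_{\phi\otimes\bar\phi},\Phi_{\phi'\otimes\bar\phi'})$. Since $S$ splits in $E$, the local terms are $\alpha$, $\alpha$ and $\alpha^2$. Let $\mathcal L$ and $\mathcal L_\chi$ be the quotients of $L$-values in the first two cases. The central value over $E$ is the product of the two central values over $F$. Together with \eqref{factor}, this gives
\[
y=\frac{c_N}4\mathcal L\alpha,\qquad
b^2y=\frac{c_N}4\mathcal L_\chi\alpha,\qquad
|a|^2y^2=\frac{c_N^2}4\,\frac{\mathcal L\mathcal L_\chi}{\RR(\pi)\RR(\sigma)}\,\alpha^2 .
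\]
So $|a|^2=4b^2/(\RR(\pi)\RR(\sigma))$, and \eqref{zz} becomes
\[
|z(\pi)|^2|z(\sigma)|^2=4\RR(\pi)\RR(\sigma).
\]
By induction $|z(\sigma)|^2=2\RR(\sigma)\neq0$, and the theorem follows.
\end{proof}

\section{A divisibility of automorphic periods}\label{s6}

\subsection{Hecke algebras and Selmer groups}\label{TWsec}
Let $N\ge2$ and let $\pi$ be $E$-stable. Fix a level $C=\prod C_v$ with $\pi_f^C\ne0$ and with $C_v=U_N(\OO_v)$ at the inert places. Let $C_E$ be the level over $E$ that equals $C_v\times C_v$ at the split places and consists of the integral points at the inert places. Put $C'=C_E\cap U'_N(\A_f)$, so that $\vol C_E=(\vol C')^2$. We take $C$ and $C_E$ neat.

Let $S_0$ be a finite set of finite places. We require that it contain the places above the rational primes ramified in $L$, and the places where $C_v\neq U_N(\OO_v)$. Put
\[
d=\sum_{\pi'}\dim(\pi'_f)^C,
\]
where $\pi'$ runs over the packet of $\pi$.

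Let $r:\Gal(\overline F/F)\to\mathcal G_N(\OO)$ be the extension of $\rho_\Pi$ to the group of Clozel--Harris--Taylor \cite[\S2.1]{CHT}. Its adjoint representation realizes $\Ad$. We put $\Sel(\Ad)=H^1_f(F,\mathrm{ad}\,r\otimes\KK/\OO)$, and similarly for the twist.

\begin{assumption}[TW]\leavevmode
\begin{enumerate}
\item The prime $p$ is at least $2(N+1)$, lies below no place of $S_0$, and does not divide $d$.
\item The Hodge--Tate weights of $\rho_\Pi$ lie in an interval of length at most $p-2$.
\item The restriction of $\bar\rho_\Pi$ to $\Gal(\overline L/L(\zeta_p))$ is absolutely irreducible.
\item At each place of $F$ or $E$ above $S_0$, every local lifting of $\bar r$ is minimally ramified, in the sense of \cite{LTXZZ}.
\end{enumerate}
\end{assumption}

The condition $p\nmid d$ is automatic in the semistable case. Suppose that every place with $C_v\ne U_N(\OO_v)$ splits in $K$, that $\pi_v$ has an Iwahori-fixed vector there, and that $C_v$ is an Iwahori subgroup or its pro-unipotent radical. Then $d$ divides a power of $N!$.

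For $*=F$ or $E$, let $M_*$ be the $\OO$-module of algebraic modular forms of the given weight and level over $*$, localized at the maximal ideal of $\bar r$. Let $\TT_*$ be the spherical Hecke algebra acting faithfully on it. It is reduced, and we take $\OO$ large enough that all its eigensystems have values in $\OO$. If $\lambda$ is the eigensystem of $\pi$, the congruence number $\eta_\pi$ is a generator of $\lambda(\TT_F[\ker\lambda])$. We define $\eta_{\pi_E}$ in the same way.

Let $R_*$ classify the deformations of $\bar r$ over $*$, with fixed multiplier, that are Fontaine--Laffaille at $p$ and unramified outside $S_0$ and $p$. We use the theorem of Liu--Tian--Xiao--Zhang--Zhu \cite[\S3.6]{LTXZZ}, which extends \cite{CHT}:
\begin{quote}
Under (TW), the map $R_*\to\TT_*$ is an isomorphism of complete intersections, and $M_*$ is free over $\TT_*$.
\end{quote}

The local deformation rings in that theorem are formally smooth. The local conditions that they define with divisible coefficients are therefore the images of those with $\KK$-coefficients, which are the groups $H^1_f$. So the cotangent module of $R_*$ at our eigensystem is dual to the Bloch--Kato Selmer group over $*$. For a complete intersection, the length of the cotangent module is the valuation of the congruence number \cite{Len}. With Shapiro's lemma we get
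\begin{equation}\label{sel}
\ord\eta_\pi=\len\Sel(\Ad),\qquad
\ord\eta_{\pi_E}=\len\Sel(\Ad)+\len\Sel(\Ad\otimes\chi_E).
\end{equation}

Restriction of deformations gives a map $\TT_E\to\TT_F$. It is surjective, because restriction from $F$ to $E$ is injective on $H^1(\mathrm{ad}\,\bar r)$ for odd $p$. Let $\mathfrak a$ be its kernel. We also write $\lambda$ for the composite $\TT_E\to\TT_F\to\OO$, and $e_\lambda\in\TT_E\otimes\KK$ for its idempotent.

\subsection{An integral interpretation of the Galois period}
By (TW), the coefficient representation over $E$ has irreducible reduction. Up to scaling, its only stable lattice is $W=W_0\otimes W_0^\vee$, where $W_0$ is the coefficient lattice for $U'_N$. The trace $W\to\OO$ is $U'_N$-invariant. Define $\mathcal Z:M_E\to\OO$ by
\[
\mathcal Z(\Psi)=\sum_{y\in U'_N(F)\backslash U'_N(\A_f)/C'}\chi'(y)^{N-1}\tr\Psi(y).
\]
The same formula defines a linear form on the forms with coefficients in $W^\vee$. Since $C_E$ is neat, summation over the class set pairs the two modules of forms perfectly. This second linear form therefore gives an element $\mathfrak z\in M_E$.

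\begin{lemma}\label{selfint}
We have $\mathcal Z(e_\lambda\mathfrak z)=2d\,\RR(\pi)$. In particular $\RR(\pi)$ is algebraic.
\end{lemma}

\begin{proof}
The modules of forms, the linear form $\mathcal Z$ and the vector $e_\lambda\mathfrak z$ all have models over $\overline\Q$. Extend scalars to $\C$, and use the norm $\|\Psi\|^2=\sum_x\|\Psi(x)\|^2_{\mathrm{HS}}$. Then $\mathfrak z$ represents $\mathcal Z$, so $\mathcal Z(e_\lambda\mathfrak z)$ is the squared norm of $\mathcal Z$ on the $\lambda$-eigenspace.

The formula $\Phi(g)=\tr(g_\infty^{-1}\Psi(g_f))$ identifies this eigenspace with the $U'_N(F_\infty)C_E$-invariant forms in the packet of $\Pi_L$. Put $\delta=\operatorname{rank}W_0$. Schur orthogonality gives
\[
\|\Phi\|^2=\delta^{-1}\vol(C_E)\|\Psi\|^2,\qquad Z_N(\Phi)=\vol(C')\,\mathcal Z(\Psi).
\]
By Lemma \ref{rigid}, only the members $\pi'_E$ of the packet contribute. In such a member $\Phi=\Phi_{1\otimes X}$, with $X\in\mathrm{End}((\pi'_f)^C)$. Then $\|\Phi\|^2=\delta\|X\|^2$ and $Z_N(\Phi)=z(\pi')\,\delta\tr X$. Hence
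\[
\frac{|\mathcal Z(\Psi)|^2}{\|\Psi\|^2}=|z(\pi')|^2\frac{|\tr X|^2}{\|X\|^2}.
\]
By Theorem \ref{formula}, the maximum of this quotient is $2\RR(\pi)\dim(\pi'_f)^C$. Now sum over $\pi'$.
\end{proof}

\begin{lemma}\label{kill}
The ideal $\mathfrak a$ annihilates $\mathcal Z$ and $\mathfrak z$.
\end{lemma}

\begin{proof}
Let $\lambda'$ be an eigensystem of $\TT_E$ at which $\mathcal Z$, or equivalently $\mathfrak z$, has a non-zero component. Let $r'$ be its deformation. Since $M_E$ is torsion-free and $\TT_E$ is reduced, it suffices to show that $\lambda'$ factors through $\TT_F$.

The group $\Gal(E/F)$ acts on $R_E=\TT_E$, and a point of $\TT_E$ is determined by its representation of $\Gal(\overline L/L)$. By Lemma \ref{rigid}(2), the point $\lambda'$ is fixed. Take $g\in\Gal(\overline K/K)$ that is non-trivial on $L$. There is then a lift $\tilde g$ of $\bar r(g)$, with the prescribed multiplier, such that $\tilde g\,r'(h)\,\tilde g^{-1}=r'(ghg^{-1})$ for all $h$. Lifts with such a property are unique, because $H^0(E,\mathrm{ad}\,\bar r)=0$. Hence $\tilde g^2=r'(g^2)$, and $r'$ extends to $\Gal(\overline F/F)$. As $E/F$ is unramified, the extension satisfies the local conditions that define $R_F$.
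\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Assume $\mathrm{(TW)}$. There is an element $u\in\TT_F$ such that
\[
\frac{\Omega(\pi_{1,E})}{\Omega(\pi_1)^2}\sim\lambda_1(u)
\]
for every representation $\pi_1$ that contributes to $M_F$, with eigensystem $\lambda_1$. In particular, Theorem \ref{thmA} holds.
\end{theorem}

\begin{proof}
Both Hecke algebras are Gorenstein, so
\[
\TT_E[\mathfrak a]=\Hom_{\TT_E}(\TT_F,\TT_E)\simeq\Hom_\OO(\TT_F,\OO)\simeq\TT_F .
\]
Let $\nu$ be a generator of $\TT_E[\mathfrak a]$. Then $\TT_E[\ker\lambda]=\TT_F[\ker\lambda]\cdot\nu$, which gives $\lambda(\nu)\sim\eta_{\pi_E}/\eta_\pi$.

Let $\tau$ be a generator of $\Hom_\OO(\TT_E,\OO)$. The isomorphism $t\mapsto t\tau$ carries $\TT_E[\ker\lambda]=\OO\,\eta_{\pi_E}e_\lambda$ onto $\OO\lambda$. Therefore $\tau(e_\lambda)\sim\eta_{\pi_E}^{-1}$.

Since $M_E$ is free, Lemma \ref{kill} allows us to write
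\[
\mathfrak z=\nu\,\mathfrak z_0,\qquad \mathcal Z=\tau\circ(\nu\mathcal Z_0),
\]
with $\mathfrak z_0\in M_E$ and $\mathcal Z_0\in\Hom_{\TT_E}(M_E,\TT_E)$. Let $u$ be the image of $\mathcal Z_0(\mathfrak z_0)$ in $\TT_F$. Lemma \ref{selfint} gives
\[
2d\,\RR(\pi)=\tau(e_\lambda)\lambda(\nu)^2\lambda(u)\sim\frac{\eta_{\pi_E}}{\eta_\pi^2}\,\lambda(u).
\]
By \eqref{factor}, we have $\Omega(\pi_E)/\Omega(\pi)^2=\RR(\pi)\eta_\pi^2/\eta_{\pi_E}$. Since $p\nmid2d$, this proves the formula for $\pi$.

The element $u$ was defined without reference to $\lambda$. Every $\pi_1$ is $E$-stable, because its Galois representation is irreducible over $L$. It also has the same value of $d$, namely the rank of $M_F$ over $\TT_F$. So the formula holds for every $\pi_1$.

Now $\lambda(u)\in\OO$ gives $\Omega(\pi)^2\mid\Omega(\pi_E)$, and \eqref{sel} turns this into the inequality of Theorem \ref{thmA}. Equality holds if and only if $u$ is a unit of the local ring $\TT_F$. That condition does not depend on $\pi_1$.
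\end{proof}

\subsection{Results for self-dual representations}
Suppose that $\Pi$ is the base change of a self-dual regular algebraic cuspidal representation $\Pi_0$ of $\GL_N(\A)$, with Galois representation $\rho_0$. Write $\mathrm{End}(\rho_0)=\mathfrak g\oplus\mathfrak s$ for the decomposition into skew-adjoint and self-adjoint parts. For $V=\mathfrak g$, $\mathfrak s\otimes\chi_K$ or $\mathfrak s\otimes\chi_{K'}$, put
\[
\partial(V)=\ord\frac{L(1,V\otimes\chi_E)}{L(1,V)}-\len\Sel(V\otimes\chi_E)+\len\Sel(V).
\]

\begin{cor}\label{selfdual}
Assume that the hypotheses of Theorem \ref{thmA} hold for the descent of $\Pi_{0,K}$, and also for that of $\Pi_{0,K'}$ with the roles of $K$ and $K'$ exchanged. Then
\[
|\partial(\mathfrak s\otimes\chi_K)|\le\partial(\mathfrak g).
\]
If $\partial(\mathfrak g)=0$, then the Conjecture holds for both descents.
\end{cor}

\begin{proof}
The two adjoint representations are $\mathfrak g\oplus(\mathfrak s\otimes\chi_K)$ and $\mathfrak g\oplus(\mathfrak s\otimes\chi_{K'})$. Since $\chi_{K'}=\chi_K\chi_E$, we have $\partial(\mathfrak s\otimes\chi_{K'})=-\partial(\mathfrak s\otimes\chi_K)$. Theorem \ref{thmA} gives $\partial(\mathfrak g)\pm\partial(\mathfrak s\otimes\chi_K)\ge0$.
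\end{proof}

When $N=3$ and $\Pi_0$ is the adjoint lift of a Hilbert modular form, $\mathfrak g$ is the trace-zero adjoint representation of that form. The condition $\partial(\mathfrak g)=0$ is then the period relation for $\GL_2$. Suppose that the form comes from $\Q$ and that $E$ is a compositum of real quadratic fields, as in the example of \S\ref{setting}. This condition then follows from the Bloch--Kato formulas of \cite{DFG} and \cite{TU}, whenever the hypotheses of those papers hold.

\end{document}
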